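# Crystalline Discriminant and Signature

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a smooth projective variety of even dimension in characteristic $p$, we determine the Witt class of the intersection form on the crystalline Tate classes of middle degree. In particular, Ogus's conjecture on the crystalline discriminant holds for all smooth projective varieties. The proof uses double point degenerations and the Hilbert scheme of two points. It needs neither a lifting nor resolution of singularities.

## Introduction

Let $X$ be a smooth projective variety of pure dimension $n=2m$ over an algebraically closed field $k$ of characteristic $p>0$. Put $K=W(k)[1/p]$, $H^j(X)=H^j_{\rm crys}(X/W(k))[1/p]$ and $b_j=\dim H^j(X)$. We write $\varphi$ for Frobenius, and the twist $(a)$ replaces $\varphi$ by $p^{-a}\varphi$.

The line $\det\big(H^n(X)(m)\big)$ has a $\varphi$-invariant generator, unique up to $\mathbb Q_p^\times$. Pairing this generator with itself gives the *crystalline discriminant*
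$$\operatorname{disc}(X)\in\mathbb Q_p^\times/\mathbb Q_p^{\times2}.$$
Ogus [16, Sect. 3] introduced this invariant and conjectured a formula for it in terms of the Betti numbers. In the present normalization the formula reads as follows.

**0.1. Conjecture.** $\operatorname{disc}(X)=(-1)^{mb_n+b_0+b_1+\cdots+b_{n-1}}$.

For a complex projective manifold, the right-hand side is the determinant of the middle cohomology lattice, and the formula is known when $X$ lifts to characteristic zero. Further special cases and an $l$-adic analogue were considered by J. Suh. Related constraints on Frobenius polynomials appear in [6]. To my knowledge the general case has remained open.

For $l\ne p$, Pál [17] recently proved, by means of Laumon's Fourier transform, that the Witt class of $H^n(X,\mathbb Q_l(m))$ is $\tau(X)\langle1\rangle$. Here $\tau(X)$ is the $L$-genus,
$$\tau(X)=\sum_i\chi(X,\Omega^i_X).$$

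We prove a signature theorem at the remaining prime. It has an additional term, which depends on the slopes. Consider the quadratic space over $\mathbb Q_p$
$$T(X)=H^n(X)(m)^{\varphi=1},$$
and the integers
$$e(X)=\sum_{i<m}(-1)^i(m-i)\chi(X,\Omega_X^i),\qquad s(X)=\sum_j(-1)^j\sum_{\lambda<m}(m-\lambda).$$
In the last sum $\lambda$ runs over the slopes of $H^j(X)$, with multiplicity. Let $\mathcal W(\mathbb Q_p)$ be the Witt group of quadratic forms, and let $\eta$ be the class of the anisotropic form of rank four. It has order two.

**0.2. Theorem.** *For every prime $p$ and every $X$ as above,*
$$[T(X)]=\tau(X)\langle1\rangle+\big(e(X)-s(X)\big)\,\eta\quad\text{in }\mathcal W(\mathbb Q_p).$$

**0.3. Corollary.** *Conjecture (0.1) holds for every smooth projective $X$. Moreover, the isocrystal $H^n(X)$ with its cup product is determined up to isomorphism by the slopes of $H^*(X)$ and the numbers $\chi(X,\Omega_X^i)$.*

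Projectivity is used through Bertini's theorem. Proper varieties which are not projective are not treated here.

The geometric input is valid in any characteristic. Following [11], a *double point degeneration* of $X$ to $A\cup B$ is a flat projective morphism from a smooth variety to a smooth connected curve, having $X$ as one closed fiber and the divisor $A+B$ as another. Here $A$ and $B$ are smooth and meet transversally. Varieties may be disconnected or empty.

**0.4. Theorem.** *Let $k$ be any algebraically closed field, and let $n\ge1$. Let $\delta$ be a function on the isomorphism classes of smooth projective $k$-varieties of pure dimension $n$, with values in an abelian group. Assume:*

(a) *$\delta(X)=\delta(A)+\delta(B)$ for every double point degeneration;*

(b) *$\delta$ vanishes on projective bundles $\mathbb P(F)$ with $\operatorname{rank}F\ge2$.*

*Then the subgroup $G$ generated by the values of $\delta$ satisfies $G=2G$.*

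We apply this, by induction on the dimension, to the difference of the two sides of (0.2). Since $\mathcal W(\mathbb Q_p)$ is killed by $8$, the difference vanishes.

The idea of obtaining divisibility from the involution of $X\times X$ goes back to Quillen's work on complex cobordism [18]; compare also the degree formulas of Rost and Merkurjev [12]. The pencils in (1.2) are of the kind used in [11]. The invariant of Sect. 2 is a form of the Kottwitz invariant [9], whose constancy in families is due to Rapoport and Richartz [19]. We prove directly the version that we need.

Sect. 1 contains the proof of (0.4). Sect. 2 treats isocrystals with a quadratic form, and Sect. 3 follows them through a degeneration. In Sect. 4 we deduce (0.2) and (0.3).

## 1. Additive Invariants

In this section $k$, $n$, $\delta$ and $G$ are as in (0.4). We write $\mathbb P(F)$ for the bundle of lines in $F$, and $\xi$ for $\mathcal O(1)$. Picard groups are written additively.

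**1.1. Blow-ups.** Applied to constant families, (a) shows that $\delta$ is additive on disjoint unions and that $\delta(\emptyset)=0$.

Let $S\subset X$ be a smooth, nowhere dense closed subvariety with normal bundle $N$. Deformation to the normal cone degenerates $X$ to $\mathrm{Bl}_SX\cup\mathbb P(N\oplus\mathcal O)$. By (a) and (b),
$$\delta(\mathrm{Bl}_SX)=\delta(X).\tag{1.1.1}$$

**1.2. Proposition.** *For the smooth projective varieties $Z$ of pure dimension $n+r$, $r\ge 0$, there are symmetric multi-additive maps*
$$\operatorname{Pic}(Z)^r\to G,\qquad(L_1,\dots,L_r)\mapsto(L_1\cdots L_r)_Z,$$
*equal to $\delta(Z)$ for $r=0$, such that for every smooth divisor $E\subset Z$,*
$$(\mathcal O(E)\cdot L_2\cdots L_r)_Z=(L_2\cdots L_r)_E.\tag{1.2.1}$$

*Proof.* We use induction on $r$. Fix $L_2,\dots,L_r$, and put $f(E)=(L_2\cdots L_r)_E$ for a smooth divisor $E$. We first show that
$$f(E)=f(A)+f(B)\tag{1.2.2}$$
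whenever $A,B,E$ are smooth, $E\sim A+B$, and $A+B+E$ is a reduced divisor with normal crossings.

By multi-additivity we may take $L_2,\dots,L_r$ very ample. Cut by general members of these systems, transversal to all strata. By (1.2.1) for smaller $r$, this reduces (1.2.2) to the case $r=1$.

Now blow up $A\cap E$, and then the intersection of the proper transforms of $B$ and $E$. This resolves the pencil spanned by $A+B$ and $E$. Indeed, the pencil is locally $[xy:z]$, and in the two charts of the first blow-up it becomes $[y:z']$ and $[x'y:1]$.

Discard the components of $Z$ which meet none of the three divisors. We obtain a double point degeneration of $E$ to $A\cup\mathrm{Bl}_{A\cap B\cap E}B$. So (1.2.2) follows from (a) and (1.1.1).

For very ample $L$, put $g(L)=f(E)$ with $E\in|L|$ smooth. Two choices of $E$ give the same value: compare each with a general third one, using (1.2.2) with $B=\emptyset$. By (1.2.2), $g$ is additive on very ample classes. It therefore extends to a homomorphism on $\operatorname{Pic}(Z)$.

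Let $A$ be any smooth divisor. Choose a general very ample $B$ such that $A+B$ is very ample, and a general $E\in|A+B|$. Then
$$g(\mathcal O(A))=f(E)-f(B)=f(A).$$

We define $(L_1\cdots L_r)_Z=g(L_1)$. This is multi-additive and satisfies (1.2.1). On very ample classes it is the value of $\delta$ on a general complete intersection, so it is symmetric. ∎

**1.3. Lemma.** *If $\beta:Z'\to Z$ is the blow-up of a smooth, nowhere dense center, then*
$$(\beta^*L_1\cdots\beta^*L_r)_{Z'}=(L_1\cdots L_r)_Z.$$

*Proof.* We may take the $L_i$ very ample. Choose general $H_i\in|L_i|$. Each $H_1\cap\dots\cap H_j$ is smooth and transversal to the center. Its inverse image is therefore its blow-up along a smooth center. Apply (1.2.1) $r$ times on both sides, and then (1.1.1). ∎

**1.4. Lemma.** *Let $\pi:\mathbb P(F)\to S$ be a projective bundle of dimension $n+r$, where $S$ is smooth and projective of pure dimension at most $n$. Let each of $L_1,\dots,L_r$ be either $\xi$ or a pull-back from $S$. Then $(L_1\cdots L_r)_{\mathbb P(F)}$ equals $\delta(S)$ if $\dim S=n$ and all the $L_i$ are $\xi$. In all other cases it is zero.*

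*Proof.* We use induction on $r$. If $r=0$, either $\mathbb P(F)=S$ or (b) applies.

Let $r>0$, so that $\operatorname{rank}F\ge2$. Suppose first that some $L_i$ is a pull-back. By additivity we may assume that it is $\pi^*\mathcal O(H)$ for a smooth divisor $H$. Then (1.2.1) reduces the product to one on $\mathbb P(F|_H)$. This vanishes by induction, because $\dim H<n$.

Suppose next that all the $L_i$ are $\xi$. Choose $M$ with $\xi+\pi^*M$ very ample. A general member of this system is smooth. Equivalently, the corresponding map $F\to M$ vanishes transversally along a smooth, possibly empty, subvariety of $S$.

By (1.3) and (1.1.1) we may blow up that subvariety. Then $F$ has a line bundle quotient, with kernel $F'$ say. The smooth divisor $\mathbb P(F')$ has class $\xi$ modulo pull-backs. By the first case,
$$(\xi^r)_{\mathbb P(F)}=(\xi^{r-1})_{\mathbb P(F')},$$
and the induction hypothesis applies. ∎

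**1.5. Proof of (0.4).** Let $X$ be connected of dimension $n$. Its Hilbert scheme of two points $Z$ is smooth and projective of dimension $2n$. The universal family is a finite flat morphism of degree two,
$$q:\widetilde Z=\mathrm{Bl}_\Delta(X\times X)\to Z.$$
These facts hold in every characteristic.

Let $E=\mathbb P(T_X)$ be the exceptional divisor. Its normal bundle is $-\xi$, so (1.2.1) and (1.4) give
$$(\mathcal O(E)^n)_{\widetilde Z}=(-1)^{n-1}\delta(X).\tag{1.5.1}$$

Evaluation at the two ordered points defines a map $q^*q_*\mathcal O_{\widetilde Z}\to\mathcal O_{\widetilde Z}^{\oplus2}$. Locally its source is $\mathcal O[u]/((u-x)(u-y))$, where $x-y$ is an equation of $E$. So its determinant has divisor $E$. Hence
$$\mathcal O(E)=q^*L,\qquad L=-\det q_*\mathcal O_{\widetilde Z}.$$

The cover $\widetilde Z$ embeds in the $\mathbb P^1$-bundle $\pi:P=\operatorname{Proj}\operatorname{Sym}(q_*\mathcal O_{\widetilde Z})\to Z$. It is a smooth divisor of class $2\xi+\pi^*M$ for some $M$. Therefore
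$$(\mathcal O(E)^n)_{\widetilde Z}=2\big(\xi\cdot(\pi^*L)^n\big)_P+\big(\pi^*M\cdot(\pi^*L)^n\big)_P.$$

Write $L$ and $M$ as differences of very ample classes. The last term then becomes a combination of values of $\delta$ on $\mathbb P^1$-bundles over smooth $(n-1)$-dimensional complete intersections in $Z$. It vanishes by (b). Thus (1.5.1) gives $\delta(X)\in2G$. ∎

## 2. Orthogonal Isocrystals

We attach a Witt class to an isocrystal with a quadratic form, and show that it does not change under specialization. We use two facts from [10, Ch. VI]:

- The group $\mathcal W(\mathbb Q_p)$ is killed by $8$.
- A form over $\mathbb Q_p$ of rank $2r$ and determinant $(-1)^r$ is either hyperbolic, or the sum of a hyperbolic form and the norm form of the quaternion division algebra.

**2.1. Definitions.** Let $k$ be algebraically closed of characteristic $p$, and let $\sigma$ be the Frobenius of $K$. An *orthogonal isocrystal* is an isocrystal $(V,\varphi)$ over $K$ with a nondegenerate symmetric form satisfying $\langle\varphi x,\varphi y\rangle=\sigma\langle x,y\rangle$.

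The Dieudonné–Manin theorem gives
$$V=(V^\varphi\otimes_{\mathbb Q_p}K)\perp(V_-\oplus V_+).\tag{2.1.1}$$
Here $V_-$ and $V_+$ are the parts of negative and positive slope. They are isotropic and dual to each other. Define $\operatorname{disc}V$ by a $\varphi$-invariant generator of $\det V$. Then
$$\operatorname{disc}V=(-1)^{\dim V_-}\operatorname{disc}V^\varphi.\tag{2.1.2}$$

The functor $V\mapsto V^\varphi$ is exact. So for a $\varphi$-stable isotropic subspace $I\subset V$ we have
$$[V^\varphi]=[(I^\perp/I)^\varphi]\quad\text{in }\mathcal W(\mathbb Q_p).\tag{2.1.3}$$

Let $s(V)\in\mathbb Z$ be minus the sum of the slopes of $V_-$, and put
$$\theta(V)=[V^\varphi]+s(V)\eta.$$
This is additive for orthogonal sums. It is unchanged by an extension of algebraically closed base fields.

Call $V$ *neutral* if $\dim V=2r$ and $\operatorname{disc}V=(-1)^r$. The field $K$ is $C_1$ by Lang's theorem, so the quadratic space underlying a neutral $V$ has a hyperbolic basis.

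**2.2. Lemma.** *Let $V$ be neutral, and let $g$ be the matrix of $\varphi$ in a hyperbolic basis. Then $g\in SO_{2r}(K)$, and*
$$\theta(V)=v(\operatorname{sn}g)\,\eta,$$
*where $\operatorname{sn}$ is the spinor norm and $v$ is the valuation with $v(p)=1$.*

*Proof.* The matrix $g$ is orthogonal. Suppose that $\det g=-1$. An invariant generator of $\det V$ is then $x$ times the wedge of the basis, where $\sigma x=-x$. So $\operatorname{disc}V=(-1)^rx^2$, and $x^2$ is not a square in $\mathbb Q_p$. This contradicts neutrality.

A change of hyperbolic basis replaces $g$ by $h^{-1}g\sigma(h)$ with $h\in O_{2r}(K)$. This preserves the parity of $v(\operatorname{sn}g)$. Both sides of the formula are additive, so by (2.1.1) there are three cases to check.

(i) If $V=V_-\oplus V_+$, we can take $g=\operatorname{diag}(a,{}^ta^{-1})$, where $a$ is the matrix of $\varphi$ on $V_-$. The spinor norm is $\det a$, of valuation $-s(V)$.

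(ii) If $V$ comes from a hyperbolic plane over $\mathbb Q_p$, we can take $g=1$. Both sides are zero.

(iii) Suppose that $V$ comes from the quaternion division algebra. Then $V=M_2(K)$ with quadratic form $\det$, and
$$\varphi(x)=\Pi\,\sigma(x)\,\Pi^{-1},\qquad\Pi=\begin{pmatrix}0&1\\p&0\end{pmatrix}.$$
Up to a sign, the matrix units form a hyperbolic basis. In this basis $g$ is conjugation by $\Pi$, whose spinor norm is $\det\Pi=-p$. Both sides equal $\eta$. ∎

**2.3. Families.** Put $R=W(k)[[t]]$ with $\sigma(t)=t^p$, and let $\Lambda=R[1/p]$. This is a principal ideal domain with unit group $p^{\mathbb Z}\times R^\times$.

Let $C$ be a completed algebraic closure of $k((t))$, and put $\mathbb A=W(\mathcal O_C)$. There is a Frobenius-equivariant map $R\to\mathbb A$ with $t\mapsto[t]$. Composing it with the maps from $\mathbb A$ to $W(k)$ and to $W(C)$, we get
$$\Lambda\to K,\qquad\Lambda\hookrightarrow W(C)[1/p].$$
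We write $M_0$ and $M_C$ for the two base changes of a $\Lambda$-module $M$.

A *$\varphi$-module* is a finitely generated $\Lambda$-module $M$ with an isomorphism $\sigma^*M\to M$. Such a module is free. Indeed, its torsion submodule has finite dimension over $K$. As $\sigma$ is finite flat of degree $p$, the functor $\sigma^*$ multiplies that dimension by $p$, so the dimension is zero.

**2.4. Proposition.** *Let $M$ be a $\varphi$-module with a perfect symmetric form satisfying $\langle\varphi x,\varphi y\rangle=\sigma\langle x,y\rangle$. Then $\theta(M_0)=\theta(M_C)$.*

*Proof.* Let $\epsilon$ generate $\det M$, and write $\varphi\epsilon=u\epsilon$. Compatibility with the form gives $u\in R^\times$. After rescaling $\epsilon$ by an element of $W(k)^\times$, we may assume $u\equiv1\bmod t$. Then $\prod_{i\ge0}\sigma^i(u)\cdot\epsilon$ is an invariant generator, and its self-pairing lies in $\Lambda^\sigma=\mathbb Q_p$.

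Thus $M_0$ and $M_C$ have the same discriminant. After adding a constant form of rank one or two, we may assume that both are neutral.

We claim that $M\otimes_\Lambda\mathbb A[1/p]$ has a hyperbolic basis. Take the $W(C)$-lattice spanned by a hyperbolic basis of $M_C$. The ring $W(C)$ is the $p$-adic completion of $\mathbb A[1/[t]]$. So by [1] this lattice glues with $M\otimes\mathbb A[1/p]$ to a vector bundle on the punctured spectrum of $\mathbb A$. On this bundle, $x\mapsto\langle x,x\rangle/2$ is a quadratic form with perfect associated pairing.

Restriction from $\operatorname{Spec}\mathbb A$ to the punctured spectrum is an equivalence on vector bundles [5, Lemma 4.6]. Hence the bundle and its form extend to a nondegenerate quadratic space of even rank over $\mathbb A$. This space is hyperbolic, because $\mathbb A$ is strictly henselian. This proves the claim. The same gluing shows that $\operatorname{Pic}\mathbb A[1/p]=0$.

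Let $g$ be the matrix of $\varphi$ in a hyperbolic basis over $\mathbb A[1/p]$. It has determinant $1$, by (2.2) applied to $M_C$. Its spinor norm lies in
$$H^1(\mathbb A[1/p],\mu_2)=(p^{\mathbb Z}\times\mathbb A^\times)/\text{squares}.$$
The images of this class in $K$ and in $W(C)[1/p]$ therefore have valuations of the same parity. Now apply (2.2). ∎

## 3. Double Point Degenerations

Throughout this section $n=2m\ge2$. Lemma (3.3) and Proposition (3.4) compare the cohomology of a nearby fiber with that of the two components.

**3.1. Notation.** For $Z$ smooth and projective, put
$$h_Z(y)=\sum_i(-1)^i\chi(Z,\Omega_Z^i)\,y^i,\qquad\nu_Z(y)=\sum_j(-1)^j\sum_\lambda y^\lambda,$$
where $\lambda$ runs over the slopes of $H^j(Z)$. For $a\in\mathbb Z$, define a linear functional by $E_a(y^\lambda)=\max(a-\lambda,0)$. For $X$ of dimension $n$ we then have
$$\tau(X)=h_X(-1),\qquad e(X)=E_m(h_X),\qquad s(X)=E_m(\nu_X).$$

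We make $V(X)=\bigoplus_jH^j(X)(m)$ an orthogonal isocrystal. On $H^n$ we use the cup product. On $H^j\oplus H^{2n-j}$, for $j<n$, we use the symmetric hyperbolic form defined by Poincaré duality. Since $2\eta=0$,
$$\theta(V(X))=[T(X)]+s(X)\eta.\tag{3.1.1}$$

**3.2. The limit isocrystal.** Let $\mathcal X\to\operatorname{Spec}k[[t]]$ be projective and strictly semistable of relative dimension $n$. Assume that its special fiber is $Y=A\cup B$, with $A$ and $B$ smooth, and put $D=A\cap B$. We allow $B=\emptyset$. The connected components of $\mathcal X$ can be treated separately, so we assume that the fibers are geometrically connected.

With the log structures defined by $t$, this morphism is log smooth of Cartier type. We use the following properties of its log crystalline cohomology $R\Gamma(\mathcal X/R)$; see [7, Sect. 2] and [4, Ch. 7].

- It commutes with derived base change.
- It is a perfect complex, since it is $p$-complete and reduces modulo $p$ to log de Rham cohomology.
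- Its linearized Frobenius is an isomorphism after inverting $p$.

Thus each $M^j=H^j(\mathcal X/R)[1/p]$ is a $\varphi$-module, and is free by (2.3). Base change gives
$$M_C^j=H^j(\mathcal X_C),\qquad M_0^j=H^j_{\log}(Y),$$
where the last group is the Hyodo–Kato cohomology of $Y$.

Let $\ell\in M^2$ be the hyperplane class of a projective embedding. The quotient $M^{2n}/\Lambda\ell^n$ is a torsion $\varphi$-module, so it is zero. Define $\operatorname{Tr}:M^{2n}\to\Lambda$ by sending $\ell^n$ to the degree of the embedding. Over $C$ this is the usual trace.

The cup product pairing between $M^j$ and $M^{2n-j}$ is perfect. Indeed, it is perfect over $C$, so its cokernel is again a torsion $\varphi$-module.

We can now apply (2.4) to $\bigoplus_jM^j(m)$. Define $T(Y)$ and $\nu_Y$ using $H^*_{\log}(Y)$. We obtain
$$[T(\mathcal X_C)]+E_m(\nu_{\mathcal X_C})\,\eta=[T(Y)]+E_m(\nu_Y)\,\eta.\tag{3.2.1}$$

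We also use the weight spectral sequence [13], [14]. It is compatible with Frobenius and converges to $H^*_{\log}(Y)$. Its $j$-th row is
$$H^{j-2}(D)(-1)\xrightarrow{\ \gamma\ }H^j(A)\oplus H^j(B)\xrightarrow{\ \rho\ }H^j(D),\tag{3.2.2}$$
placed in the columns $-1,0,1$. Up to signs, $\rho$ is the difference of the restrictions and $\gamma$ is the difference of the Gysin maps.

**3.3. Lemma.** *We have*
$$h_{\mathcal X_C}=h_A+h_B-(1+y)h_D,\qquad\nu_Y=\nu_A+\nu_B-(1+y)\nu_D.$$

*Proof.* The second formula follows from (3.2.2).

For the first, let $\omega^i$ be the locally free sheaf of relative log $i$-forms. Its Euler characteristic is the same on both fibers. Its restrictions to $A$ and $B$ are $\Omega^i_A(\log D)$ and $\Omega^i_B(\log D)$. Its restriction to $D$ is an extension of $\Omega_D^{i-1}$ by $\Omega_D^i$. The Mayer–Vietoris and residue sequences give
$$\chi(\Omega^i_{\mathcal X_C})=\chi(\Omega^i_A)+\chi(\Omega^i_B)+\chi(\Omega_D^{i-1})-\chi(\Omega_D^i),$$
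which is the assertion. ∎

**3.4. Proposition.** *Assume that $k=\overline{\mathbb F}_p$ and that $\mathcal X$ comes from a double point degeneration over $k$. Then*
$$[T(Y)]=[T(A)]+[T(B)].$$

*Proof.* We use rigid cohomology [2], [3]. It agrees with $H^*$ on smooth projective varieties, and it has a Mayer–Vietoris sequence for $Y=A\cup B$.

Choose finitely many relatively very ample line bundles on $\mathcal X$ which generate a group containing $\mathcal O(Y_a)$ for every irreducible component $Y_a$ of $Y$. They embed $\mathcal X$ in a product $P$ of projective spaces. There are Frobenius-equivariant homomorphisms of $H^*(P)$-algebras
$$\operatorname{sp}:H^*_{\rm rig}(Y)\to H^*_{\rm crys}(Y/W(k))[1/p]\to H^*_{\log}(Y).$$
The first is Berthelot's map, which restricts forms on the tube of $Y$ in $P$ to the completed divided power envelope. The second is induced by the morphism that forgets the log structures.

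We first check that
$$\operatorname{Tr}(\operatorname{sp}u)=\operatorname{Tr}_A(u|_A)+\operatorname{Tr}_B(u|_B)\qquad\text{for }u\in H^{2n}_{\rm rig}(Y).\tag{3.4.1}$$
For classes coming from $P$, this is the constancy of intersection numbers in a flat family.

These classes span. Indeed, the traces on the $Y_a$ identify $H^{2n}_{\rm rig}(Y)$ with $\bigoplus_aK$. Let $\ell$ be the class of one of the chosen bundles. The matrix $(\ell^{n-1}\cdot Y_a\cdot Y_b)$ is minus the Laplacian of a connected graph with positive edge weights. Its columns therefore span the vectors with coordinate sum zero. The vector $(\ell^n\cdot Y_a)$ has positive sum. This proves (3.4.1).

Next put $V=H^n(A)\oplus H^n(B)$ and $U=\operatorname{Ker}\rho\subset V$. The maps $\rho$ and $\gamma$ are adjoint, so $U^\perp=\operatorname{Im}\gamma$. The composite $\rho\gamma$ is multiplication by $c_1(N_{D/A})+c_1(N_{D/B})$, which is zero. Thus $U^\perp\subset U$, and (2.1.3) gives
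$$[T(A)]+[T(B)]=\big[(U/U^\perp)(m)^\varphi\big].\tag{3.4.2}$$

All our data are defined over a finite field, so the cohomology groups carry a linear Frobenius commuting with $\varphi$. By [8], the $j$-th row of (3.2.2) is pure of weight $j$. Hence there is a $\varphi$-stable decomposition by weights,
$$H^n_{\log}(Y)=N_{n-1}\oplus N_n\oplus N_{n+1},\qquad\dim N_n\le\dim U/U^\perp.$$
Since $H^{2n}_{\log}(Y)$ has weight $2n$, the outer summands are isotropic, dual to each other, and orthogonal to $N_n$. So
$$[T(Y)]=[N_n(m)^\varphi].\tag{3.4.3}$$

The exact sequence $H^{n-1}(D)\to H^n_{\rm rig}(Y)\to U\to0$ identifies $U$ with the weight $n$ part of $H^n_{\rm rig}(Y)$. So $\operatorname{sp}$ induces a $\varphi$-equivariant map $U\to N_n$. By (3.4.1) this map preserves the forms.

Its kernel is therefore contained in the radical $U^\perp$ of $U$. The bound on $\dim N_n$ now forces it to induce an isometry $U/U^\perp\simeq N_n$. Comparing (3.4.2) with (3.4.3) finishes the proof. ∎

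## 4. Signature Formula

**4.1. The defect.** Let $Z$ be smooth and projective of pure dimension $z$, and put $f_Z=h_Z-\nu_Z$. Serre and Poincaré duality give $y^zf_Z(1/y)=f_Z(y)$. Also $f_Z(1)=0$, since the Hodge, de Rham and crystalline Euler characteristics agree. These two facts imply $f_Z'(1)=0$.

We have $E_a(y^\lambda)-E_{z-a}(y^{z-\lambda})=a-\lambda$. Hence
$$E_a(f_Z)=E_{z-a}(f_Z)\in\mathbb Z.\tag{4.1.1}$$
The integrality holds because each slope times its multiplicity is an integer.

For $X$ of pure dimension $2m$ over any algebraically closed field of characteristic $p$, define
$$\delta(X)=[T(X)]-h_X(-1)\langle1\rangle-E_m(f_X)\,\eta\in\mathcal W(\mathbb Q_p).$$
Theorem (0.2) asserts that $\delta(X)=0$. The defect is unchanged by extension of the base field. By (3.2.1) with $B=\emptyset$, it is also unchanged by smooth specialization over $k[[t]]$.

**4.2. Lemma.** *Let $P=\mathbb P(F)\to S$ have dimension $2m$, and let $r=\operatorname{rank}F$. Then $\delta(P)=0$ if $r$ is even, and $\delta(P)=\delta(S)$ if $r$ is odd.*

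*Proof.* Put $z=\dim S=2m-r+1$. The projective bundle formula gives
$$H^{2m}(P)(m)=\bigoplus_{i=0}^{r-1}H^{2m-2i}(S)(m-i)\,\xi^i.$$
The sum $I$ of the terms with $2i<r-1$ is isotropic. If $r$ is even, then $I^\perp=I$. If $r$ is odd, then $I^\perp/I$ is $H^z(S)(z/2)$ with its cup product. By (2.1.3), $[T(P)]$ is $0$ or $[T(S)]$ respectively.

The functions $h_P$ and $\nu_P$ are obtained from $h_S$ and $\nu_S$ by multiplication by $1+y+\dots+y^{r-1}$. So $h_P(-1)$ is $0$ or $h_S(-1)$ respectively. Finally,
$$E_m(f_P)=\sum_{a=z-m}^{m}E_a(f_S).$$
By (4.1.1) the terms for $a$ and $z-a$ cancel modulo $2$. Only the term $a=z/2$ can remain, and it occurs exactly when $r$ is odd. ∎

**4.3. Proof of (0.2).** First let $k=\overline{\mathbb F}_p$. We use induction on the even integer $n$. For a point the formula is clear.

Let $n=2m\ge2$. By (4.2) and the induction hypothesis, $\delta$ satisfies condition (b) of (0.4) in dimension $n$.

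Consider a double point degeneration of $X$ to $A\cup B$. By smooth specialization, $\delta(X)$ is the defect of the geometric generic fiber. Applying (3.2.1), (3.3) and (3.4) at the fiber $A\cup B$, we get
$$\delta(X)=\delta(A)+\delta(B)+\big(E_m(f_D)+E_{m-1}(f_D)\big)\eta.$$
Since $\dim D=2m-1$, the last coefficient is even by (4.1.1). So condition (a) holds as well.

By (0.4), the subgroup $G\subset\mathcal W(\mathbb Q_p)$ generated by the defects in dimension $n$ satisfies $G=2G=8G=0$.

Now let $k$ be arbitrary. Then $X$ is a base change of the generic fiber of a smooth projective family over a smooth connected $\overline{\mathbb F}_p$-variety $S$. Choose étale coordinates at a closed point $x\in S$, and send them to algebraically independent elements of $t\,\overline{\mathbb F}_p[[t]]$. This defines an injective local homomorphism
$$\mathcal O_{S,x}\to\overline{\mathbb F}_p[[t]].$$
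By (4.1), $\delta(X)$ equals the defect of the fiber at $x$, which is zero. ∎

**4.4. Proof of (0.3).** The anisotropic form of rank four has determinant $1$. So (0.2) and (2.1.2) give $b_n\equiv\tau(X)\bmod2$ and
$$\operatorname{disc}(X)=(-1)^{(b_n-\tau(X))/2}.$$

Write $h_X=\sum c_iy^i$, so that $c_i=c_{n-i}$, and put $\chi=h_X(1)$. Modulo $2$ we have $\chi\equiv c_m\equiv b_n$, and
$$\frac{\chi-\tau(X)}2=\sum_{i\ \rm odd}c_i\equiv mc_m,\qquad\frac{\chi-b_n}2\equiv\sum_{j<n}b_j.$$
This gives (0.1).

For the second assertion, (2.1.1) shows that $H^n(X)(m)$ is determined by its slopes and by $T(X)$. The slopes give the dimension of $T(X)$, and (0.2) gives its Witt class. ∎

**4.5. Examples.** (i) For a K3 surface, $\tau=-16$ and $e=2$. If the height is finite, then $s=2$ and $T(X)$ is hyperbolic. If the surface is supersingular, then $s=1$ and $[T(X)]=\eta$, in agreement with Ogus's description [15]. In particular, $[T(X)]$ alone is not constant in families.

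(ii) For a supersingular abelian surface, $\tau=e=0$ and $s=-1$, so $[T(X)]=\eta$. This agrees with the structure of the rational Néron–Severi group, which is the sum of a hyperbolic plane and a negative quaternion norm form.

**4.6. Remark.** The method also gives a new proof of Pál's theorem. For $l\ne p$, put
$$\delta_l(X)=[H^n(X,\mathbb Q_l(m))]-\tau(X)\langle1\rangle\in\mathcal W(\mathbb Q_l).$$
In the proof of (3.4), replace $H^*_{\log}(Y)$ by the cohomology of the geometric generic fiber, with a lift of Frobenius acting on it. Use the ordinary specialization map and the weight spectral sequence of [20]. Sect. 2 is then not needed, and (4.2) and (4.3) give $\delta_l=0$.

This is a cobordism argument without resolution of singularities, of the kind asked for in [17, Remark 1.14].
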